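# Exact Max Clique on Pseudo-Disks and Planar Metrics

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic quasi-polynomial-time algorithm for **Maximum Clique** in pseudo-disk graphs and in intersection graphs of geodesic disks of any planar metric. No representation is needed. In particular, a largest set of vertices of diameter at most $\Delta$ in an edge-weighted planar graph can be found in quasi-polynomial time.

For Euclidean disks, Bonamy, Bonnet, Bousquet, Charbit and Thomassé obtained an approximation scheme from the fact that the complement of a disk graph has no two anticomplete odd cycles. Grelier conjectured the same obstruction for convex pseudo-disks. We prove it for all pseudo-disks, for non-piercing regions, and for geodesic disks. We then show how to use it to solve the problem exactly. Planarity is necessary: on every closed surface other than the sphere, Maximum Clique for geodesic disks is NP-hard, and has no approximation scheme unless the Exponential Time Hypothesis (ETH) fails.

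## 1 Introduction

Many algorithms for disks use only one of two weak properties. The first is that two boundaries cross at most twice, which defines *pseudo-disks*. The second is that the objects are balls of a shortest-path metric in the plane, which defines *geodesic disks*. Homothets of a strictly convex body are examples of the first kind. Balls in a planar graph, on a terrain, or in a polygon with holes are examples of the second, and their boundaries may cross arbitrarily often [2].

Maximum Clique has resisted both generalizations. The known arguments rely on centers and straight lines, and the problem becomes APX-hard for ellipses, whose boundaries may cross four times [1]. This paper shows that either weak property suffices for an exact quasi-polynomial algorithm.

**Previous results.** Maximum Clique is polynomial for unit disks [7], and for disks with a bounded number of radii [16]. Bonnet et al. [4] proved that the complement of a disk graph has no two anticomplete odd cycles, and derived an exact algorithm running in time $2^{\tilde O(n^{2/3})}$. Bonamy et al. [3] turned this obstruction into a randomized EPTAS, and established it for unit balls of $\mathbb R^3$. Dvořák and Pekárek [9] removed the VC-dimension hypothesis from that scheme, and gave a QPTAS for Maximum Independent Set when the number of anticomplete odd cycles is bounded.

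Bonnet, Grelier and Miltzow [5] extended the obstruction to homothets of a centrally symmetric convex set. Grelier [14] conjectured it, together with an EPTAS, for convex pseudo-disks. He proved the case where one of the two cycles is a triangle. We know of no published approximation scheme for general pseudo-disks or geodesic disks.

**Our results.** Formal definitions are in Section 2. Non-piercing graphs include all pseudo-disk graphs, and geodesic disks of the sphere include all the metric examples above.

**Theorem 1.** *Maximum Clique can be solved deterministically in time $2^{O(\log^8 n)}$ on $n$-vertex non-piercing graphs and geodesic disk graphs of the sphere, without a representation.*

Hence neither problem is NP-hard, unless all of NP has quasi-polynomial algorithms. We do not obtain polynomial time. Theorem 1 follows at once from the next two statements, where $\mathrm{iocp}$ is the maximum number of pairwise anticomplete odd cycles.

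**Theorem 2.** *If $G$ is a non-piercing graph or a geodesic disk graph of the sphere, then $\mathrm{iocp}(\overline G)\le 1$.*

**Theorem 3.** *Given $t\ge1$ and an $n$-vertex graph $G$ with $\mathrm{iocp}(G)\le t$, a maximum independent set of $G$ can be found deterministically in time $2^{O(t\log^8 n)}$.*

Theorem 2 proves Grelier's structural conjecture on pseudo-disks, without convexity. The algorithmic conjecture follows.

**Corollary 4.** *Maximum Clique has a randomized EPTAS on both classes of Theorem 1, without a representation.*

Finally, the sphere cannot be replaced by any other surface.

**Theorem 5.** *Let $\Sigma$ be a closed surface other than the sphere. Maximum Clique is NP-hard on geodesic disk graphs of $\Sigma$, even with equal radii and a given representation. Unless the ETH fails, some constant approximation ratio cannot be achieved in time $2^{n^{0.99}}$, where $n$ is the number of disks.*

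We now outline the two main proofs.

**From the obstruction to an exact algorithm.** Take a fractional matching of value $b$. An independent set $I$ of size more than $b$ contains at least one unit of unmatched mass. We move this mass along alternating walks until less than one unit remains in $I$. That is impossible, so the process must stop early, and it stops only by finding an independent set larger than $b$.

The difficulty is to know where to put the mass. We route it along odd closed walks, many pairs of which must be adjacent. If a stretch adjacent to many walks lies in $I$, guessing it reveals vertices outside $I$ on all these walks. If no such stretch lies in $I$, spreading the mass over many stretches leaves little of it in $I$. Branching on an object adjacent to many members of a small family is an idea from [12, 19].

**The obstruction is topological.** Two anticomplete odd cycles of lengths $p$ and $q$ in $\overline G$ give a copy of $K_{p,q}$ in $G$. A certain crossing count is odd in every plane drawing of $K_{p,q}$. For $p=q=3$ this is the classical argument of van Kampen, Hanani and Tutte [21]. The geometric objects provide a drawing in which the count is even.

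**Organization.** Section 2 contains definitions and a lemma on 2-CNF formulas. Section 3 proves Theorem 3. Section 4 proves the geometric results, and Section 5 lists consequences and questions.

## 2 Preliminaries

**Graph notations.** Two vertex sets are *anticomplete* if they are disjoint and no edge joins them. We write $\overline G$, $\alpha(G)$ and $\omega(G)$ for the complement, the independence number and the clique number. For $f,z\in\mathbb R^V$, let $f(z)=\sum_v f_vz_v$ and $|f|=\sum_v f_v$. Sets are identified with their indicator vectors.

**Non-piercing graphs.** A *region* is a compact connected subset of the plane bounded by finitely many disjoint simple closed polygonal curves. We consider finite families of regions whose boundaries meet only in finitely many crossings. A family is *non-piercing* [20] if $X\setminus Y$ is connected or empty for any two members $X,Y$.

Let $P$ be any set of points avoiding the boundaries. The associated *non-piercing graph* joins two regions when they share a point of $P$. Taking all points off the boundaries gives the usual intersection graph. Pseudo-disks are non-piercing, and can be made polygonal by a homeomorphism.

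**Geodesic disk graphs.** A metric space is *geodesic* if any two points are joined by a path whose length is their distance. In such a space, closed balls with centers $c,c'$ and radii $r,r'$ intersect exactly when $d(c,c')\le r+r'$.

A *geodesic disk graph of a surface $\Sigma$* is an intersection graph of closed balls in a geodesic space that has a continuous injection into $\Sigma$. For example, a connected graph embedded in $\Sigma$ with positive edge lengths is such a space, when its edges are viewed as intervals. Sets of diameter at most $\Delta$ correspond to cliques of balls of radius $\Delta/2$.

**Formulas and contradictions.** We use 2-CNF formulas with *hard* clauses and positively weighted *soft* clauses. The *implication digraph* has the literals as vertices. A clause $a\vee b$ gives the arcs $\neg a\to b$ and $\neg b\to a$.

A *contradiction* is a closed directed walk containing a literal and its negation. Its *mirror* is obtained by reversing it and negating every literal; this is a contradiction using the same clauses. A *packing* gives weights $\lambda_W\ge0$ to contradictions so that the total use of each soft clause, counted with multiplicity over its arcs, is at most its weight. The *value* of the packing is $\sum_W\lambda_W$.

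The next lemma is a standard use of region growing [11]; see [17] for its application to 2-CNF formulas. We prove the form we need.

**Lemma 6.** *Suppose a formula has $N$ variables, at most $m$ soft clauses, and satisfiable hard clauses. In polynomial time one can find a packing of some value $\nu$, supported on at most $m$ contradictions, and an assignment that satisfies the hard clauses and violates soft weight at most $12\ln(2N+1)\,\nu$.*

*Proof.* If there is no contradiction, the formula is satisfiable and we take $\nu=0$. Otherwise, consider the packing linear program over contradictions formed by two simple paths. Its dual assigns lengths $\ell_c\ge0$ to soft clauses, and length $0$ to hard clauses, so that every contradiction has length at least $1$. It minimizes $\sum_c w_c\ell_c$, where $w_c$ is the weight of $c$.

The dual is separated by shortest paths. The ellipsoid method [15] therefore gives optimal lengths and a basic optimal packing, of common value $\nu>0$.

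We assign variables in steps. At each step we keep only the clauses whose variables are all unassigned, and let $d$ be the distance in their digraph. Choose an unassigned literal $p$ with $d(p,\neg p)\ge1/2$. For $\rho<1/4$, the ball $B_\rho=\{q:d(p,q)\le\rho\}$ contains no complementary pair, since $d(q,\neg p)=d(p,\neg q)$. No hard arc leaves it. Setting its literals to true satisfies every remaining clause that involves its variables, except possibly the soft clauses with an arc leaving $B_\rho$. Let $c(\rho)$ be the total weight of these arcs.

Define
$$v(\rho)=\frac{\nu}{N}+\sum_{\text{soft arcs }a=(q,q')} w_a\min\{\ell_a,\max(0,\rho-d(p,q))\}.$$
This function is continuous, takes values in $[\nu/N,\ \nu/N+2\nu]$, and has right derivative at least $c(\rho)$. So some $\rho<1/4$ satisfies $c(\rho)\le4\ln(2N+1)\,v(\rho)$.

Let $\bar v(\rho)\ge v(\rho)$ be $\nu/N$ plus the sum of $w_a\ell_a$ over the soft arcs with tail in $B_\rho$. Among the at most $2N$ distinct balls, we use one minimizing $c/\bar v$. There are at most $N$ steps, and each arc contributes to $\bar v$ in at most one of them. The chosen values of $\bar v$ thus sum to at most $3\nu$. ∎

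## 3 Maximum Independent Set with few anticomplete odd cycles

Let $G$ have vertex set $V$ with $|V|=n\ge2$, and let $\mathrm{iocp}(G)\le t$. Set
$$m=(n+2)^2,\qquad \Gamma=\lceil12\ln(4n+5)\rceil,\qquad R=\lceil8\Gamma\ln(4n)\rceil,\qquad L=16R.$$
Fix an integer $1\le b\le n$. We look for an independent set of size more than $b$.

Let $H$ be obtained from $G$ by adding a vertex $o$ adjacent to all of $V$ and to itself, and let $E=E(H)$. The graphs $G$ and $H$ have the same independent sets. For $z\in\mathbb R^V$, put $z_o=0$ and define
$$s_{uv}(z)=1-z_u-z_v\quad(uv\in E),\qquad s_y(z)=\sum_{e\in E}y_es_e(z)\quad(y\in\mathbb R^E).$$
If $I$ is independent, then $s_e(I)$ equals $1$ when $e$ has no end in $I$, and $0$ otherwise.

A *state* is a pair of nonnegative rational vectors $y\in\mathbb Q^E$ and $\mu\in\mathbb Q^V$ such that
$$|z|=b+\mu(z)-s_y(z)\qquad\text{for all }z\in\mathbb R^V. \tag{1}$$
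Equivalently, $y$ is a fractional matching of value $b$ with no degree constraint at $o$, and $\mu_v$ is the unmatched mass at $v$. In particular $\mu\le 1$. To get an initial state, put $y_{vo}=1$ for $b$ vertices $v$, and $\mu_v=1$ for the others.

The main step is the following lemma. It removes mass $\tau$ and deposits mass $D$, little of which lies in $I$.

**Lemma 7.** *Let $(y,\mu)$ be a state, and let $0\le T\le\mu$ with $|T|>1/4$. There is a polynomial-time procedure making at most $16tL$ guesses, each among at most $mL+1$ options, with the following behavior. Either it finds an independent set larger than $b$ before any guess, or it returns nonnegative vectors $\tau,D\in\mathbb Q^V$ and $y^+,y^-\in\mathbb Q^E$ such that:*

1. *$\tau(z)+s_{y^+}(z)=D(z)+s_{y^-}(z)$ for all $z$;*
2. *$\tau\le T$, $\ |\tau|\ge |T|/(8\Gamma)$, and $y^-\le4y$.*

*In the second case, for every independent set $I$, some sequence of guesses also gives*

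3. *$D(I)\le \frac4L\,s_y(I)$.*

*Proof.* We pack contradictions, mark positions on them, and move mass to the marks.

**Step 1: packing.** Create variables $v^1,v^2$ for every vertex $v$ of $H$, and the following clauses:

- a hard clause $\neg u^i\vee\neg v^i$ for each $uv\in E$ and $i\in\{1,2\}$;
- a soft *edge clause* $u^i\vee v^i$ of weight $y_{uv}$ for each $uv\in E$ and $i\in\{1,2\}$;
- a soft *root clause* $r^1\vee r^2$ of weight $T_r$ for each $r\in V$.

Clauses of weight zero are omitted. There are $2n+2$ variables and at most $m$ soft clauses.

An assignment satisfying the hard clauses is a pair $J_1,J_2$ of independent sets of $G$. By (1) and $T\le\mu$, the weight it violates is at least
$$s_y(J_1)+s_y(J_2)+|T|-\mu(J_1)-\mu(J_2)=|T|+2b-|J_1|-|J_2|.$$
Apply Lemma 6. If one of the two sets it returns is larger than $b$, we are done. Otherwise the packing has value at least $|T|/\Gamma$.

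Scale the packing down to value exactly $|T|/\Gamma$. Discard the contradictions with more than $2\Gamma$ root arcs. Their weight is at most $|T|/(2\Gamma)$, since the root clauses have total weight $|T|$. Then round the weights down to multiples of $1/(16\Gamma m)$, losing at most $1/(16\Gamma)\le|T|/(4\Gamma)$. We are left with a packing of at most $m$ contradictions, whose value $\nu_0$ satisfies
$$|T|/(4\Gamma)\le\nu_0\le|T|.$$

Hard arcs go from positive to negative literals, and soft arcs go the other way. Omitting superscripts, a contradiction $W$ therefore has the form
$$p_1\to\neg q_1\to p_2\to\neg q_2\to\cdots\to\neg q_k\to p_1 .$$
Here $p_iq_i\in E$. The arc $\neg q_i\to p_{i+1}$ either comes from the edge $q_ip_{i+1}$, or is a root arc with $q_i=p_{i+1}$. We call the $p_i$ the *positive positions* of $W$. The $q_i$ are the positive positions of its mirror.

Let $V(W)$ be the set of all these vertices. A vertex set *sees* $W$ if one of its vertices is adjacent in $H$ to a vertex of $V(W)$. We say that $W$ sees $W'$ if $V(W)$ does. This relation is symmetric. It holds whenever $V(W)$ and $V(W')$ intersect, because every vertex of $V(W')$ has a neighbor in $V(W')$.

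**Claim 1.** *Among any $t+1$ contradictions, two see each other.*

*Proof.* A walk from a literal to its negation has an odd number of arcs. It has an even number of root arcs, since these are exactly the arcs that change the superscript. Removing the root arcs and the superscripts gives an odd closed walk of $H$.

A contradiction containing $o$ sees all others. If none of the $t+1$ contradictions contains $o$, each contains the vertices of an odd cycle of $G$. These cycles cannot be pairwise anticomplete. ◇

**Step 2: marking.** To *serve* a contradiction $W$ is to choose $L$ *marks* among the positive positions of $W$, or among those of its mirror. Repetitions are allowed. In the second case we replace $W$ by its mirror, which preserves the packing.

For an independent set $I$, let $s_W(I)$ be the sum of $s_e(I)$ over the edge-clause arcs of $W$, with multiplicity. The marks are *good for $I$* if at most $s_W(I)$ of them are at vertices of $I$.

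**Claim 2.** *With at most $16tL$ guesses, each among at most $mL+1$ options, we can serve contradictions of total weight at least $\nu_0/2$. For every independent set $I$, some sequence of guesses makes all the marks good for $I$.*

*Proof.* Let $\Lambda$ be the weight of the unserved contradictions. We repeat the following while $\Lambda>\nu_0/2$, counting only unserved contradictions.

Call $W$ *lonely* if it sees weight less than $\Lambda/(2t)$. Lonely contradictions have total weight less than $\Lambda/2$. Otherwise we could greedily choose $t+1$ of them, none seeing another, contrary to Claim 1.

Put $\theta=\Lambda/(16tL)$. A *run* is a sequence of consecutive positive positions with no root arc between them. It is *heavy* if its vertices see weight at least $\theta$.

Let $W$ be a contradiction that is not lonely. After possibly replacing it by its mirror, its positive positions see weight at least $\Lambda/(4t)=4L\theta$. If a single position is heavy, we select it as a run of length one.

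Otherwise, cut $W$ at its root arcs, or at an arbitrary soft arc if it has none. This gives at most $2\Gamma$ runs. From each, repeatedly remove a shortest heavy prefix. Every removed prefix sees weight less than $2\theta$, and every remainder sees less than $\theta$. If $h$ prefixes are removed in all, then
$$4L\theta\le 2\theta h+2\Gamma\theta,$$
so $h\ge L$. We select $L$ of these disjoint heavy runs.

At most $mL$ runs are selected. We guess one of them whose vertices all lie in $I$, or guess that there is none.

*A run is guessed.* We serve every contradiction it sees, by placing all $L$ marks at a vertex adjacent to the run. If the guess is correct, these vertices are outside $I$. The weight $\Lambda$ drops by at least $\theta$.

*No run is guessed.* We serve every $W$ that is not lonely. If a single heavy position was selected on $W$, we place all marks there. If the guess is correct, its vertex is outside $I$.

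Otherwise we mark the first position of each of the $L$ selected runs. Suppose the guess is correct and such a mark is in $I$. Its run is not contained in $I$, so it has consecutive positions with $p_i\in I$ and $p_{i+1}\notin I$. As $p_iq_i\in E$, we have $q_i\notin I$, and hence $s_{q_ip_{i+1}}(I)=1$. The runs are disjoint, so the marks are good for $I$.

The second case at least halves $\Lambda$ and ends the loop. The first multiplies $\Lambda$ by at most $1-1/(16tL)$. So there are at most $16tL$ guesses. ◇

**Step 3: moving the mass.** Give the literal $v^i$ the value $z_v$, and its negation the value $1-z_v$. Along a hard arc coming from $e$, the value increases by $s_e(z)$. Along an edge-clause arc coming from $e$, it decreases by $s_e(z)$. Consider a mark at a vertex $p$ of a served contradiction $W$.

Suppose $W$ has a root arc. Take the last one before the mark, and let $r$ be its vertex. Summing along the subwalk from $r$ to the mark gives
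$$z_r+\sum_{\text{hard}}s_e(z)=z_p+\sum_{\text{soft}}s_e(z). \tag{2}$$

Suppose $W$ has no root arc. Take complementary literals on $W$, and sum along the two subwalks from these literals to the mark. Their initial values add up to $1$, and $1=z_r+s_{ro}(z)$ for every $r\in V$. Thus, for any choice of $r$,
$$z_r+s_{ro}(z)+\sum_{\text{hard}}s_e(z)=2z_p+\sum_{\text{soft}}s_e(z). \tag{3}$$
Each arc occurrence of $W$ appears at most once in (2), and at most twice in (3).

We add these identities over all marks, with coefficient $\lambda_W/L$. In the identities (2), the total coefficient of $z_r$ on the left is at most $T_r$, by the packing constraint on the root clause. In the identities (3), we choose $r$ greedily, splitting coefficients if necessary, so that this bound still holds. This is possible since $\nu_0\le|T|$.

The sum has the form stated in item 1; the terms $z_o$ vanish. We have $\tau\le T$, and $|\tau|$ is the served weight, which is at least $|T|/(8\Gamma)$. Each edge $e$ gives two clauses of weight $y_e$, and each arc occurrence appears at most twice, so $y^-\le4y$. Finally, if all marks are good for $I$, then
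$$D(I)\le\frac2L\sum_W\lambda_W\,s_W(I)\le\frac4L\,s_y(I). \qquad ∎$$

**Proof of Theorem 3.** A *sweep* transforms a state $(y,\mu)$ as follows. Start with $T=\mu$. While $|T|>1/4$, apply Lemma 7 to $(y,\mu)$ and $T$, and replace $T$ by $T-\tau$. If an independent set larger than $b$ appears, stop and return it.

Each application multiplies $|T|$ by at most $1-1/(8\Gamma)$, so there are at most $R$ applications. Let $\tau,D,y^+,y^-$ now denote the sums of their outputs. With $\delta=1/(4R)$, put
$$\mu'=\mu+\delta(D-\tau),\qquad y'=y+\delta(y^+-y^-).$$
These vectors are nonnegative because $\tau\le\mu$ and $y^-\le4Ry$. They satisfy (1) by item 1. So $(y',\mu')$ is a state.

Suppose $I$ is independent and $|I|>b$. By (1), every state satisfies
$$\mu(I)\ge1+s_y(I)\ge1. \tag{4}$$
At the end of a sweep, $\tau(I)\ge\mu(I)-1/4\ge\frac34\mu(I)$. With the right guesses, item 3 gives
$$D(I)\le\frac{4R}{L}\,s_y(I)\le\frac14\mu(I).$$
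Therefore $\mu'(I)\le(1-\frac1{8R})\,\mu(I)$.

Initially $\mu(I)\le n$. After $K=\lfloor8R\ln n\rfloor+1$ complete sweeps we would have $\mu(I)<1$, contradicting (4). So some sequence of guesses finds an independent set larger than $b$ within $K$ sweeps.

The algorithm tries all sequences of guesses for $b=1,2,\dots$, starting from a single vertex. The first $b$ for which no sequence succeeds is $\alpha(G)$. A sequence contains at most $K\cdot R\cdot16tL=O(t\log^7n)$ guesses, each with $n^{O(1)}$ options. A sweep multiplies the common denominator of the state by at most $16\Gamma m\cdot L\cdot4R$, so all numbers have polynomial size. The running time is $2^{O(t\log^8n)}$. ∎

## 4 Pseudo-disks, geodesic disks and other surfaces

For polygonal curves $A,B$ in general position, let $\mathrm{cr}(A,B)$ be their number of crossings. If both are closed, this number is even.

Let $p,q\ge3$ be odd. Take distinct points $x_i$ ($i\in\mathbb Z_p$) and $y_j$ ($j\in\mathbb Z_q$) in the plane, and polygonal curves $\gamma_{i,j}$ from $x_i$ to $y_j$, in general position. Call $\gamma_{i,j}$ and $\gamma_{i',j'}$ *opposite* if $i'=i\pm1$ and $j'=j\pm1$.

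**Lemma 8.** *The total number of crossings between opposite curves is odd.*

*Proof.* The four curves opposite to $\gamma_{i,j}$ form a closed curve through $x_{i-1},y_{j-1},x_{i+1},y_{j+1}$. Replace $\gamma_{i,j}$ by another curve with the same ends. The old and new curves also form a closed curve, so the parity of the total is unchanged.

By a piecewise linear homeomorphism, we may put the $x_i$ on one line and the $y_j$ on a parallel line. We then replace the curves, one at a time, by segments.

For each $(i,j)$, the points $x_i,x_{i+1},y_j,y_{j+1}$ carry two opposite pairs, and every opposite pair arises once in this way. The four points form a convex quadrilateral, and exactly one of the two pairs consists of its diagonals. The total is therefore $pq$. ∎

For pseudo-disks, the next observation is due to Buzaglo, Pinchasi and Rote [6].

**Lemma 9.** *Let $X,Y$ belong to a non-piercing family. Let $A\subseteq X$ be a curve with both ends outside $Y$, and let $B\subseteq Y$ be a curve with both ends outside $X$. Then $\mathrm{cr}(A,B)$ is even.*

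*Proof.* Close $A$ by a curve in $X\setminus Y$, and close $B$ by a curve in $Y\setminus X$. The two closed curves meet only where $A$ meets $B$. ∎

**Proof of Theorem 2.** Suppose $\overline G$ has anticomplete odd cycles, formed by objects $X_i$ ($i\in\mathbb Z_p$) and $Y_j$ ($j\in\mathbb Z_q$). In $G$, every $X_i$ is adjacent to every $Y_j$, while consecutive objects of either cycle are non-adjacent.

*Geodesic disks.* Let $x_i,y_j$ be the centers and $r_i,r'_j$ the radii. Let $\gamma_{i,j}$ be a shortest path from $x_i$ to $y_j$. Suppose two opposite paths $\gamma_{i,j}$ and $\gamma_{i',j'}$ meet. The triangle inequality at a common point gives
$$d(x_i,x_{i'})+d(y_j,y_{j'})\le d(x_i,y_j)+d(x_{i'},y_{j'})\le r_i+r_{i'}+r'_j+r'_{j'}.$$
This is impossible, since $d(x_i,x_{i'})>r_i+r_{i'}$ and $d(y_j,y_{j'})>r'_j+r'_{j'}$.

Opposite paths thus have disjoint compact images in the sphere. They remain disjoint under a sufficiently close polygonal approximation with distinct points $x_i,y_j$. Removing an unused point of the sphere gives a plane drawing with no crossing between opposite curves. This contradicts Lemma 8.

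*Non-piercing regions.* Choose $c_{i,j}\in P\cap X_i\cap Y_j$. This point lies outside $X_{i\pm1}$ and outside $Y_{j\pm1}$. Perturb these points so that they are distinct, without changing the regions that contain them. Choose further distinct points $x_i$ and $y_j$ in the interiors of $X_i$ and $Y_j$.

Draw a curve $A_{i,j}\subseteq X_i$ from $x_i$ to $c_{i,j}$, and a curve $B_{i,j}\subseteq Y_j$ from $c_{i,j}$ to $y_j$, all in general position. Let $\gamma_{i,j}$ be their concatenation. Crossings between opposite curves are of three types.

The number of crossings between an $A$-part and a $B$-part is
$$\sum_{i,j}\mathrm{cr}\bigl(A_{i,j-1}\cup A_{i,j+1},\ B_{i-1,j}\cup B_{i+1,j}\bigr).$$
The first curve in each term lies in $X_i$ and has its ends outside $Y_j$. The second lies in $Y_j$ and has its ends outside $X_i$. Each term is even by Lemma 9.

For crossings between two $A$-parts, fix $i$ and put $C_j=A_{i+1,j-1}\cup A_{i+1,j+1}$. The contribution of $X_i$ and $X_{i+1}$ is $\sum_j\mathrm{cr}(A_{i,j},C_j)$. For $j\ne0$, apply Lemma 9 to $A_{i,j}\cup A_{i,0}\subseteq X_i$ and $C_j\subseteq X_{i+1}$. We obtain
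$$\sum_j\mathrm{cr}(A_{i,j},C_j)\equiv\sum_j\mathrm{cr}(A_{i,0},C_j)=2\sum_j\mathrm{cr}(A_{i,0},A_{i+1,j})\equiv0\pmod 2.$$

Crossings between two $B$-parts are handled symmetrically. The total is even, which again contradicts Lemma 8. ∎

Applying Theorem 3 to $\overline G$ with $t=1$ now proves Theorem 1.

**Proof of Corollary 4.** Call a pair of objects *exposed* if some point lies in both and in no other object. We first show that the exposed pairs form a planar graph.

For non-piercing regions, Raman and Ray [20] give a planar graph on the regions in which those containing any given point induce a connected subgraph. This graph contains every exposed pair.

For geodesic disks, draw an exposed pair by joining both centers to a witness point along shortest paths. If the path from a center $c$ to a witness $w$ meets the path from $c'$ to $w'$, then
$$d(c,w')+d(c',w)\le d(c,w)+d(c',w').$$
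So one of these two disks contains the other's witness. Edges with no common end are therefore disjoint, and the graph is planar by the Hanani–Tutte theorem [21].

We now use the sampling argument of Clarkson and Shor [8]. Assume $\omega=\omega(G)\ge2$, and keep each object independently with probability $1/\omega$. Each edge of $G$ has a witness point lying in at most $\omega$ objects. It becomes an exposed pair of the sample with probability at least $1/(e\omega^2)$. Hence $|E(G)|\le3e\omega n$.

The same bound applies to every induced subgraph. Repeatedly deleting a vertex of minimum degree thus gives an order in which each vertex has fewer than $17\omega$ later neighbors.

Dvořák and Pekárek [9] give a randomized algorithm which, on an $N$-vertex graph with $\mathrm{iocp}\le1$, finds an independent set of size at least $\alpha-\eta N$ with probability at least $1-1/e$, in time $f(\eta)N^5$. For each vertex $v$, run it with $\eta=\varepsilon/18$ on the complement of the graph induced by $v$ and its later neighbors. Theorem 2 allows this. When $v$ is the first vertex of a maximum clique, the output has size at least $(1-\varepsilon)\omega$ with that probability. ∎

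We turn to other surfaces. A *co-2-subdivision* is the complement of a graph obtained by subdividing every edge of some graph twice. Bonnet et al. [4] proved that Maximum Clique is NP-hard on co-2-subdivisions, and that, under the ETH, some constant approximation ratio cannot be achieved on them in time $2^{n^{0.99}}$. As in [3], it suffices to realize all these graphs.

**Proof of Theorem 5.** Let $F$ be a graph. Number its vertices, and separately its edges, by integers in $\{1,\dots,M\}$, where $M=\max(|V(F)|,|E(F)|)$.

Take three grids $Q_0,Q_1,Q_2$ on $\{0,\dots,M\}^2$ with edges of length $1$; indices are modulo $3$. For each $i$, add two vertices, all of whose edges have length $M$:

- one adjacent to the side $x=0$ of $Q_i$ and to the side $y=M$ of $Q_{i+1}$;
- one adjacent to the side $x=M$ of $Q_i$ and to the side $y=0$ of $Q_{i+1}$.

This graph embeds in $\Sigma$. Indeed, $\Sigma$ contains three simple closed curves $\kappa_0,\kappa_1,\kappa_2$ that pairwise cross exactly once, at distinct points. Take three lines in the projective plane, or curves of slopes $0,1,\infty$ in the torus. Every other admissible surface is obtained from one of these by a connected sum away from the curves.

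Draw $Q_i$ in a small disk around $\kappa_{i-1}\cap\kappa_i$, so that $\kappa_i$ leaves through the sides $x=0,M$ and $\kappa_{i-1}$ through the sides $y=0,M$. The two arcs of $\kappa_i$ join $Q_i$ to $Q_{i+1}$. After reversing the $y$-coordinate of $Q_{i+1}$ if necessary, the two added vertices and their edges can be drawn along these arcs.

Two vertices of the same grid are at distance at most $2M$. A path from $(x,y)\in Q_i$ to $(x',y')\in Q_{i+1}$ either uses exactly two added edges or has length at least $4M$. Their distance is therefore
$$2M+\min\{x+M-y',\ M-x+y'\}=3M-|x-y'|.$$
Consequently, two balls of radius $(3M-1)/2$ centered at grid vertices are disjoint exactly when their centers are $(x,y)\in Q_i$ and $(x',y')\in Q_{i+1}$ with $x=y'$.

For each vertex $u$ of $F$, place a ball at $(u,u)\in Q_0$. For each edge $e=uv$ with $u<v$, place balls at $(e,u)\in Q_1$ and $(v,e)\in Q_2$. The disjoint pairs form exactly the 2-subdivision of $F$. ∎

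## 5 Remarks and further directions

Theorem 3 also applies to complements of unit ball graphs, by the obstruction proved in [3].

Replacing a vertex by non-adjacent twins does not increase $\mathrm{iocp}$, since anticomplete odd cycles project to anticomplete odd closed walks. Theorems 1 and 3 therefore hold for positive integer weights, with $n$ replaced by the total weight. Rounding arbitrary weights then gives a $(1-\varepsilon)$-approximation in time $2^{O(\log^8(n/\varepsilon))}$ on the classes of Theorem 1.

We have not optimized the power of the logarithm. Reaching polynomial time by this method would need a further idea, because it makes guesses with polynomially many options at each of at least logarithmically many scales. Polynomial time is known when the number of vertex-disjoint odd cycles is bounded [10].

**Problem 1.** *Is there a deterministic polynomial-time algorithm for Maximum Clique on pseudo-disk graphs, or for finding a largest set of diameter at most $\Delta$ in a planar graph?*

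The reduction in Step 1 builds on the known link between vertex covers above a matching and 2-CNF deletion [13, 18]. It uses no geometry, so any further class of metrics with bounded $\mathrm{iocp}$ is covered by Theorem 3. Theorems 1 and 5 classify the closed surfaces, and a finer classification may be possible.

**Problem 2.** *For which minor-closed classes of edge-weighted graphs can a largest set of diameter at most $\Delta$ be found in quasi-polynomial time?*
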